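\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cat}{cat}

\title{Cyclic maps and product decompositions of homotopy types,\\
  with an application to a problem of Borsuk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  A space $Y$ is a \emph{factor} of a space $X$ if $X$ is homotopy equivalent
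  to $Y\times Z$ for some $Z$. We prove that a finite polyhedron has only
  finitely many factors up to homotopy equivalence, whatever its fundamental
  group. This answers Borsuk's question whether the shape of a compact ANR has
  only finitely many prime factors. We also prove that a connected finite
  polyhedron of nonzero Euler characteristic has a unique prime factorization,
  and that it can be cancelled from products with arbitrary connected CW
  complexes.

  Both results rest on one observation: the projections belonging to two
  product decompositions of a space commute up to cyclic maps, in the sense of
  Gottlieb and Varadarajan. Cyclic maps can be added to arbitrary maps, which
  lets us turn isomorphisms of projective modules into homotopy equivalences.
\end{abstract}

\section{Introduction}

Homotopy types form a commutative monoid under the cartesian product. We call
$Y$ a \emph{factor} of $X$ if $X\simeq Y\times Z$ for some $Z$, and we call a
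noncontractible $X$ \emph{prime} if every such decomposition has $Y$ or $Z$
contractible. Borsuk studied these notions for shapes of compacta and asked
whether the shape of a compact ANR has only finitely many prime
factors~\cite{Borsuk1970}; see~\cite{Borsuk1975} for the background. In
homotopical terms, this is a question about the factors of a finite polyhedron.

Two phenomena stand in the way of an easy answer. First, cancellation fails.
Hilton and Roitberg~\cite{HiltonRoitberg} found closed simply connected
manifolds $M$ and $N$ with
\[
  M\times S^3\simeq N\times S^3
  \qquad\text{and}\qquad
  M\not\simeq N,
\]
and Charlap~\cite{Charlap} found flat manifolds that behave in the same way
with $S^1$ in place of $S^3$. So one factorization of a space need not reveal
all of its factors. Second, although every factor is a homotopy retract, a
finite polyhedron can have infinitely many inequivalent homotopy
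retracts~\cite{Kol1996}.

Our \textbf{first main result} (Theorem~\ref{thm:finite} and
Corollary~\ref{cor:borsuk}) is that the answer to Borsuk's question is
nevertheless positive. A finite polyhedron, and more generally a finitely
dominated space, has only finitely many factors, prime or not. It is a finite
product of primes, and it is so in only finitely many ways.

Our \textbf{second main result} (Theorem~\ref{thm:cancel}) shows that it is no
accident that $S^3$ and $S^1$ have Euler characteristic zero. If $Z$ is
connected and finitely dominated with $\chi(Z)\neq0$, then
\[
  X\times Z\simeq Y\times Z
  \quad\text{implies}\quad
  X\simeq Y
\]
for all connected CW complexes $X$ and $Y$, and the prime factorization of $Z$
is unique.

For both results we compare two decompositions
$Y_1\times Y_2\simeq Z_1\times Z_2$ by means of the composite
\[
  Y_2\longrightarrow Z_1\longrightarrow Y_1
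\]
of the evident inclusions and projections. It is trivial when the
decompositions agree. In general it is \emph{cyclic}
(Proposition~\ref{prop:offdiagonal}): it can be added to, and subtracted from,
any other map, as though the target were an H-space. For the first result, this
provides enough maps to bring the Jordan--Zassenhaus theorem to bear. For the
second, a nonzero Euler characteristic forces cyclic maps to be nilpotent, and
then the two decompositions have a common refinement.

\subsection{Setting and conventions}

Except in Corollary~\ref{cor:borsuk} and Remark~\ref{rem:sharp}, a \emph{space}
is a pointed connected CW complex and maps preserve base points. Products carry
the compactly generated topology. Connected complexes that are freely homotopy
equivalent are also pointed homotopy equivalent, so base points do not affect
the statements above. A space is \emph{finitely dominated} if it is a homotopy
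retract of a finite complex. This class is closed under taking factors, whereas
the class of finite homotopy types is not. Primeness always refers to
decompositions into arbitrary spaces.

\subsection{Related work}

Ko{\l}odziejczyk proved that a polyhedron with finite fundamental group
dominates only finitely many homotopy types~\cite{Kol2003}, which answers
Borsuk's question for such polyhedra. The preprint~\cite{FiniteByCyclic} treats
finite-by-cyclic fundamental groups. By~\cite{Kol1996}, counting retracts cannot
work in general. Ko{\l}odziejczyk also showed that polyhedra with virtually
polycyclic fundamental group have finite depth~\cite{Kol2007}, and that a
nontrivial FANR shape is not a proper power of itself~\cite{Kol2017}. We know of
no earlier finiteness theorem for factors that allows arbitrary fundamental
groups. The analogous question for wedge summands is not considered here.

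Unique factorization theorems are known after localization or completion, for
instance for H-spaces~\cite{Wilkerson,Gray}. The use of mapping telescopes as a
topological form of Fitting's lemma is standard in that setting, and we borrow
it. Cyclic maps were introduced by Gottlieb~\cite{Gottlieb} and
Varadarajan~\cite{Varadarajan}. Their closure properties
(Lemma~\ref{lem:cyclic}) are standard, and Lemma~\ref{lem:gottlieb} is due to
Gottlieb; we include the proofs. Proposition~\ref{prop:offdiagonal} is a
homotopical version of a classical fact from the Krull--Remak--Schmidt theory of
groups, namely that the corresponding homomorphism has central image. The idea
of counting summands with the Jordan--Zassenhaus theorem appears in Lady's work
on torsion-free abelian groups of finite rank~\cite{Lady}.

\section{Preliminaries}\label{sec:prelim}

For a space $X$ we put $\Pi(X)=\bigoplus_{n\geq1}\pi_n(X)$. We write this group
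additively, although $\pi_1(X)$ need not be abelian. Its endomorphisms are
always assumed to preserve degrees. An endomorphism is \emph{degreewise
nilpotent} if for each $n$ some power of it vanishes on $\pi_n(X)$. We write
$V(X)$ for the image of the Hurewicz homomorphism $\Pi(X)\to H_*(X;\Z)$. Its
part in degree one is $H_1(X;\Z)$.

We use the following elementary facts throughout.

\begin{description}
\item[Sums of endomorphisms.] If the images of two endomorphisms $\alpha,\beta$
  of a group commute elementwise, then the pointwise sum
  $\alpha+\beta=\beta+\alpha$ is an endomorphism. Composition distributes over
  such sums on both sides. An endomorphism is \emph{central} if its image lies
  in the centre. Central endomorphisms form an abelian group, and they can be
  added to any endomorphism.

\item[Complementary endomorphisms.] If $\alpha+\beta=1$, then $\alpha$ commutes
  with $\beta$ and restricts to an automorphism of $A=\bigcup_k\ker\beta^k$.
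  Indeed, $\alpha^2+\alpha\beta=\alpha=\alpha^2+\beta\alpha$ gives the first
  claim, so $\alpha(A)\subseteq A$. If $a\in A$ and $\alpha a=0$, then
  $a=\beta a=\beta^2a=\dots=0$. Finally, $a=\alpha a+\beta a$ shows by induction
  on $k$ that $\ker\beta^k\subseteq\alpha(A)$.

\item[Telescopes.] For $u\colon X\to X$, let $\Tel(u)$ be the reduced mapping
  telescope of $X\xrightarrow{u}X\xrightarrow{u}\cdots$. It receives a map from
  the first copy of $X$, and $\Pi(\Tel(u))$ is the colimit of $\Pi(X)$ along
  $u$. For $a\colon X\to Y$ and $b\colon Y\to X$ we have
  $\Tel(ba)\simeq\Tel(ab)$, by cofinality.
\end{description}

We also rely on three classical theorems.

\begin{description}
\item[Jordan--Zassenhaus {\cite[Theorem~26.4]{Reiner}}.] A $\Z$-order in a
  finite-dimensional semisimple $\Q$-algebra has only finitely many isomorphism
  classes of lattices of any given rank.

\item[Feit--Thompson \cite{FeitThompson}.] A finite group of odd order is
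  solvable.

\item[Hopf and Browder \cite{Hopf,Browder}.] Let $T$ be a connected H-space whose
  total integral homology is finitely generated. Then $H^*(T;\Q)$ is an exterior
  algebra on generators of odd degree, and the highest nonzero integral homology
  group of $T$ is infinite cyclic. In particular, if $\chi(T)\neq0$, then $T$ is
  acyclic, and hence contractible since $\pi_1(T)$ is abelian.
\end{description}

\section{Projections and Cyclic Maps}\label{sec:cyclic}

This section develops the tools for comparing product decompositions. No
finiteness assumptions are made. The central statement is
Proposition~\ref{prop:offdiagonal}. Together with the nilpotence criterion of
Lemma~\ref{lem:nilpotent}, it is used for both applications. The refinement
result, Proposition~\ref{prop:refinement}, is needed only for cancellation.

\subsection{Cyclic endomorphisms}

\begin{definition}[Splittings and projections]
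  A \emph{splitting} of $X$ is a homotopy equivalence
  $X\simeq X_e\times X_{e'}$. It determines an inclusion $i_e\colon X_e\to X$, a
  retraction $r_e\colon X\to X_e$ and a \emph{projection} $e=i_er_e$, and
  likewise a complementary projection $e'$. We write
  $\mu_e\colon X\times X\to X$ for $r_e\times r_{e'}$ followed by a homotopy
  inverse of the splitting.
\end{definition}

A map and the homomorphisms that it induces are denoted by the same letter. On
$\Pi(X)$, the endomorphisms $e$ and $e'$ are idempotent, their images commute,
and
\[
  e+e'=1,\qquad ee'=e'e=0,\qquad \mu_e(a,b)=ea+e'b.
\]
We identify $\Pi(X_e)$ with $e\Pi(X)$. Projections preserve the centre of
$\Pi(X)$, because the centre of a product is the product of the centres.

\begin{definition}[Realizable and cyclic endomorphisms]
  An endomorphism of $\Pi(X)$ is \emph{realizable} if it is induced by a map
  $X\to X$. An endomorphism $j$ is \emph{cyclic} if some map
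  $F\colon X\times X\to X$ induces $(a,b)\mapsto a+jb$. We call $F$ a
  \emph{witness} for $j$.
\end{definition}

The restriction of a witness to $X\times\{*\}$ induces the identity on $\Pi(X)$,
so it is a homotopy equivalence. Precomposing the first variable with its
inverse, we may assume that this restriction is homotopic to the identity. Thus
the cyclic endomorphisms are those induced by cyclic maps in the usual sense.

\begin{lemma}\label{lem:cyclic}
  Let $j$ be cyclic, let $u$ be realizable and let $e$ be a projection.
  \begin{enumerate}
  \item The endomorphism $j$ is central, and $u+j$ is realizable. In particular,
    $j$ is realizable.
  \item The cyclic endomorphisms form a group under addition.
  \item Both $ju$ and $ej$ are cyclic.
  \item The endomorphism $r_eji_e$ of $\Pi(X_e)$ is cyclic.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $F$ be a witness for $j$, and choose a map realizing $u$.

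  (1) The two factors of $\Pi(X)\times\Pi(X)$ commute, hence so do their images
  $\Pi(X)$ and $j\Pi(X)$ under $F$. The map $x\mapsto F(ux,x)$ induces $u+j$.

  (2) The first projection is a witness for $0$. If $G$ is a witness for $k$,
  then $G(F(x,y),y)$ is a witness for $j+k$. The map $(x,y)\mapsto(F(x,y),y)$
  induces the automorphism $(a,b)\mapsto(a+jb,b)$, so it has a homotopy inverse.
  The first component of that inverse is a witness for $-j$.

  (3) The map $F(x,uy)$ is a witness for $ju$. The map $\mu_e(F(x,y),x)$ induces
  $e(a+jb)+e'a=a+ejb$.

  (4) A witness is $r_eF(i_ex,i_ey)$.
\end{proof}

\begin{proposition}\label{prop:offdiagonal}
  For any two projections $e$ and $f$ of $X$, the endomorphism $efe'$ of
  $\Pi(X)$ is cyclic.
\end{proposition}
\begin{proof}
  Put $n=efe'$. We first check that $n$ is central. Its image commutes with that
  of $efe$, because the images of $e'$ and $e$ commute. It commutes with that of
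  $ef'e$, because the images of $f$ and $f'$ commute. It also commutes with that
  of $e'$, being contained in the image of $e$. As $efe+ef'e+e'=1$, it commutes
  with everything.

  Now consider the map
  \[
    F(x,y)=\mu_e\bigl(\mu_f(\mu_e(x,y),x),\,x\bigr).
  \]
  Using $ef=efe+n$, we find that it induces
  \[
    (a,b)\longmapsto efea+nb+ef'a+e'a=(1-n)a+nb.
  \]
  Since $e'e=0$, we have $n^2=0$, so $1-n$ is an automorphism with inverse
  $1+n$. Hence $F(-,*)$ has a homotopy inverse $g$, and $F(gx,y)$ is a witness
  for $n$.
\end{proof}

The roles of $e$ and $e'$ are symmetric, so $e'fe$ is cyclic too. The equations
\begin{equation}\label{eq:commute}
  ef=efe+efe'
  \qquad\text{and}\qquad
  fe=efe+e'fe
\end{equation}
therefore say that any two projections commute modulo cyclic endomorphisms.

\subsection{Nilpotence and splittings}

The homotopy groups of a finite complex need not be finitely generated. The next
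lemma allows us to work with the group $V(X)$ instead.

\begin{lemma}\label{lem:nilpotent}
  Let $m\colon X\to X$ be a map that induces zero on $V(X)$ and has abelian
  image on $\pi_1(X)$. Then $m$ is degreewise nilpotent on $\Pi(X)$.
\end{lemma}
\begin{proof}
  We may assume that $X$ has a single vertex. It suffices to show, by induction
  on $n\geq1$, that some power of $m$ is null-homotopic on the $n$-skeleton
  $X^{(n)}$.

  Since $m$ is zero on $H_1(X;\Z)$, it sends $\pi_1(X)$ into the commutator
  subgroup. Since its image is abelian, it kills that subgroup. So $m^2$ is
  trivial on $\pi_1(X)$, and hence null-homotopic on $X^{(1)}$.

  Let $n\geq2$ and suppose that $m^k$ is null-homotopic on $X^{(n-1)}$. Then
  $m^k$ factors up to homotopy through $Q=X/X^{(n-1)}$. The space $Q$ is
  $(n-1)$-connected, so its Hurewicz homomorphism in degree $n$ is injective.
  Therefore $m^k$ kills the kernel of $\pi_n(X)\to H_n(X;\Z)$. By assumption,
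  $m$ sends all of $\pi_n(X)$ into this kernel, so $m^{k+1}$ vanishes on
  $\pi_n(X)$. The restriction of $m^k$ to $X^{(n)}$ factors through $Q^{(n)}$,
  which is a wedge of $n$-spheres. It follows that $m^{k+1}m^k$ is
  null-homotopic on $X^{(n)}$.
\end{proof}

\begin{lemma}[Fitting splitting]\label{lem:fitting}
  Let $u,v\colon X\to X$ be maps whose images in $\Pi(X)$ commute. Suppose that
  $u+v=1$ on $\Pi(X)$ and that $uv$ is degreewise nilpotent. Put
  $A=\bigcup_k\ker v^k$ and $B=\bigcup_k\ker u^k$. Then $\Pi(X)=A\times B$, and
  the natural map
  \[
    X\longrightarrow\Tel(u)\times\Tel(v)
  \]
  is a splitting that induces this decomposition. If $A=0$, then $u$ is
  degreewise nilpotent.
\end{lemma}
\begin{proof}
  By Section~\ref{sec:prelim}, $u$ and $v$ commute on $\Pi(X)$, the endomorphism
  $u$ is bijective on $A$, and $v$ is bijective on $B$. In particular, the normal
  subgroups $A$ and $B$ intersect trivially.

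  Fix $n$ and choose $k$ such that $u^kv^k=0$ on $\pi_n(X)$. Then
  $u^k\pi_n(X)\subseteq A$ and $v^k\pi_n(X)\subseteq B$, which proves the last
  claim. Expanding $1=(u+v)^{2k}$ writes each $x\in\pi_n(X)$ as a sum of elements
  $u^lv^{2k-l}x$, each of which lies in $A$ or in $B$. Hence $\Pi(X)=A\times B$.

  The map from $\Pi(X)$ to its colimit along $u$ kills $B$ and is an isomorphism
  on $A$. The same holds for $v$ with $A$ and $B$ exchanged. Whitehead's theorem
  completes the proof.
\end{proof}

\subsection{Common refinements}

\begin{proposition}\label{prop:refinement}
  Suppose that $Y_1\times Y_2\simeq Z_1\times Z_2$ and that every cyclic
  endomorphism of $\Pi(Y_2)$ is degreewise nilpotent. Then there are spaces
  $P_{st}$, for $s,t\in\{1,2\}$, such that
  \[
    Y_s\simeq P_{s1}\times P_{s2}
    \qquad\text{and}\qquad
    Z_t\simeq P_{1t}\times P_{2t}.
  \]
\end{proposition}
\begin{proof}
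  We regard the two products as splittings of one space, with projections $e,e'$
  onto $Y_1,Y_2$ and $f,f'$ onto $Z_1,Z_2$. The inclusions and retractions give
  maps $a_{st}\colon Y_s\to Z_t$ and $b_{st}\colon Z_t\to Y_s$. Define
  \[
    P_{st}=\Tel(b_{st}a_{st})\simeq\Tel(a_{st}b_{st}).
  \]
  Each of the four spaces $Y_1,Y_2,Z_1,Z_2$ now carries two self-maps. On
  homotopy groups they have commuting images and sum to the identity. For
  example, they induce $efe$ and $ef'e$ on $\Pi(Y_1)$. By
  Lemma~\ref{lem:fitting}, it remains to show that their composite is degreewise
  nilpotent in each of the four cases.

  Put $n=efe'$ and $m=e'fe$. From $e'(f+f')e=0$ we get $e'f'e=-m$. From
  $ef(e+e')f'e=0$ we then get
  \[
    (efe)(ef'e)=-(efe')(e'f'e)=nm.
  \]
  So the composite for $Y_1$ is $nm$, and by symmetry the composite for $Y_2$ is
  $mn$. The latter is a cyclic endomorphism of $\Pi(Y_2)$ by
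  Proposition~\ref{prop:offdiagonal} and Lemma~\ref{lem:cyclic}, so it is
  degreewise nilpotent. Since $(nm)^{k+1}=n(mn)^km$, so is $nm$.

  The composite for $Z_1$ is $(fef)(fe'f)=fnf$. We have $nfn=nmn$, and therefore
  $(fnf)^{k+1}=f(nm)^knf$. Hence $fnf$ is degreewise nilpotent. Exchanging $f$
  and $f'$ in the whole argument settles the case of $Z_2$.
\end{proof}

\section{Application: Finiteness and Uniqueness of Factors}

We prove the finiteness theorem under weaker hypotheses than finite domination.
Recall that the Lusternik--Schnirelmann category satisfies $\cat X\leq d$ if $X$
is covered by $d+1$ open sets whose inclusions are null-homotopic. In that case
every cup product of $d+1$ classes of positive degree vanishes, also with local
coefficients.

\begin{definition}[Admissible spaces]
  A space $X$ is \emph{admissible} if $\cat X$ is finite and the groups
  $\pi_1(X)$ and $V(X)$ are finitely generated.
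\end{definition}

Finite complexes are admissible, and the three conditions pass to homotopy
retracts. So every finitely dominated space is admissible.

In Section~\ref{sec:pi1} we control the action of projections on the fundamental
group modulo its centre. In Section~\ref{sec:finite} we control their action on
$V(X)$ and combine the two. Section~\ref{sec:cancel} treats cancellation.

\subsection{The fundamental group}\label{sec:pi1}

Write $\pi=\pi_1(X)$. Let $\bar\pi$ be its quotient by the centre, and let $D$ be
its commutator subgroup. Projections act on both $\bar\pi$ and $D$.

\begin{proposition}\label{prop:pi1}
  If $X$ is admissible, then the projections of $X$ induce only finitely many
  different endomorphisms of $\bar\pi$.
\end{proposition}
\begin{proof}
  The group $M=D/[D,D]$ is a module over the Noetherian ring $\Z[\pi/D]$, and it
  is generated by the commutators of a finite generating set of $\pi$. A
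  Noetherian module has finite uniform dimension. So there is a number $\rho$
  such that $M$ is not a direct sum of more than $\rho$ nonzero submodules.

  Let $e_1,\dots,e_k$ be projections. For $\sigma\in\{0,1\}^k$, let $e_\sigma$ be
  the composite $g_1\cdots g_k$, where $g_l=e_l$ if $\sigma_l=0$ and $g_l=e_l'$
  otherwise. Nesting the maps $\mu_{e_1},\dots,\mu_{e_k}$, with $\mu_{e_1}$
  outermost, gives a map
  \[
    \mu\colon\prod_\sigma X\longrightarrow X
    \qquad\text{that induces}\qquad
    (a_\sigma)_\sigma\longmapsto\sum_\sigma e_\sigma a_\sigma .
  \]
  Thus the subgroups $G_\sigma=e_\sigma\pi$ commute with each other. They
  generate $\pi$ because $\sum_\sigma e_\sigma=1$. Consequently each $G_\sigma$
  is normal, and it is central as soon as it is abelian.

  A central endomorphism is trivial on $\bar\pi$ and on $D$. By
  \eqref{eq:commute}, all projections commute on these two groups, and so the
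  $e_\sigma$ act on them as orthogonal idempotents. We obtain direct product
  decompositions
  \[
    \bar\pi=\prod_\sigma A_\sigma,\quad A_\sigma=e_\sigma\bar\pi,
    \qquad\text{and}\qquad
    D=\prod_\sigma D_\sigma,\quad D_\sigma=e_\sigma D=[G_\sigma,G_\sigma].
  \]
  We claim that at most $\rho+\cat X$ of the groups $A_\sigma$ are nontrivial.
  Each $e_l$ acts on each $A_\sigma$ as the identity or as zero. The claim
  therefore implies that $e_1,\dots,e_k$ induce at most $2^{\rho+\cat X}$
  different endomorphisms of $\bar\pi$, which proves the proposition.

  First suppose that $A_\sigma$ is nontrivial and of finite odd order. It is
  solvable by the Feit--Thompson theorem, and hence so is its central extension
  $G_\sigma$. The group $G_\sigma$ is not central in $\pi$, so it is not abelian.
  Thus $D_\sigma$ is nontrivial and solvable, and its abelianization is nonzero.
  The module $M$ is the direct sum of the abelianizations of the normal subgroups
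  $D_\sigma$. So there are at most $\rho$ indices $\sigma$ of this kind.

  Now let $\Sigma$ be the set of those $\sigma$ for which $A_\sigma$ is infinite
  or of even order. For $\sigma\in\Sigma$, let $I_\sigma$ be the augmentation
  ideal of $\F_2[A_\sigma]$. We write $A_\sigma$ multiplicatively for the moment.
  The cocycle $g\mapsto g-1$ defines the mod $2$ Berstein--Schwarz class in
  $H^1(A_\sigma;I_\sigma)$. Its pullback along any surjection onto $A_\sigma$ is
  nonzero. Indeed, if it were a coboundary, then $\F_2[A_\sigma]$ would contain
  an invariant element of augmentation $1$, and such an element exists only for
  finite groups of odd order. Let $\beta_\sigma\in H^1(X;I_\sigma)$ be the
  pullback along $\pi\to\bar\pi\xrightarrow{e_\sigma}A_\sigma$.

  Choose a finite wedge of circles $W$ and a map $W\to X$ that is surjective on
  fundamental groups. Restricting $\mu$ gives a map
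  $\prod_{\sigma\in\Sigma}W\to X$. By orthogonality, the resulting homomorphism
  to $A_\sigma$ depends only on the coordinate $\sigma$, and it is surjective.
  So the cup product of the classes $\beta_\sigma$ pulls back to a cross product
  of nonzero classes in the groups $H^1(W;I_\sigma)$. Since $W$ is finite, the
  cellular cochain complex of $\prod_{\sigma\in\Sigma}W$ with coefficients in
  $\bigotimes_\sigma I_\sigma$ is the tensor product over $\F_2$ of the complexes
  $C^*(W;I_\sigma)$. By the K\"unneth theorem, the cross product is nonzero.
  Hence $|\Sigma|\leq\cat X$, and the claim follows.
\end{proof}

\subsection{Finiteness of the set of factors}\label{sec:finite}

Two idempotents $e,f$ of a ring $\Lambda$ are \emph{isomorphic} if
$\Lambda e\cong\Lambda f$ as left modules. Equivalently, there are
$a\in f\Lambda e$ and $b\in e\Lambda f$ with $ba=e$ and $ab=f$. We need the
following well-known consequence of the Jordan--Zassenhaus theorem.

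\begin{lemma}\label{lem:jz}
  A ring $\Lambda$ whose additive group is finitely generated has only finitely
  many isomorphism classes of idempotents.
\end{lemma}
\begin{proof}
  Being Noetherian, $\Lambda$ has a largest nilpotent ideal. Idempotents that are
  isomorphic modulo a nilpotent ideal are isomorphic~\cite[\S21]{Lam}, so we may
  assume that $\Lambda$ is semiprime. Its additive torsion is then a finite
  semiprime ideal $T$. Such an ideal is a semisimple ring, and its identity
  element is a central idempotent of $\Lambda$. Hence
  $\Lambda=T\times\Lambda_0$ with $\Lambda_0$ torsion-free and semiprime. A
  nonzero nilpotent ideal of $\Lambda_0\otimes\Q$ would meet $\Lambda_0$
  nontrivially, so this algebra is semisimple. The ring $T$ is finite, and the
  Jordan--Zassenhaus theorem applies to the direct summands of $\Lambda_0$.
\end{proof}

For an admissible space $X$, let $\Lambda\subseteq\End(V(X))$ be the subring
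generated by all projections. Let $J\subseteq\Lambda$ be the two-sided ideal
generated by the elements $efe'$, where $e$ and $f$ range over the projections.
An arbitrary element of $\Lambda$ need not come from a map, but the elements of
$J$ do.

\begin{lemma}\label{lem:ring}
  Every element of $J$ is induced by a cyclic endomorphism of $\Pi(X)$. The ring
  $\Lambda/J$ is a quotient of the product ring $\Z^N$ for some $N$.
\end{lemma}
\begin{proof}
  An element of $J$ is a sum of terms $\pm\,p\,(efe')\,q$, where $p$ and $q$ are
  products of projections. The same expression defines a cyclic endomorphism of
  $\Pi(X)$, by Proposition~\ref{prop:offdiagonal} and Lemma~\ref{lem:cyclic}. It
  induces the given element, because $\Pi(X)\to V(X)$ is a natural surjective
  homomorphism.

  The additive group of $\Lambda$ is finitely generated, so finitely many
  projections generate $\Lambda$ as a ring. They commute modulo $J$
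  by~\eqref{eq:commute}. A ring generated by $k$ commuting idempotents is a
  quotient of $\Z^{2^k}$.
\end{proof}

\begin{proposition}\label{prop:criterion}
  Let $e$ and $f$ be projections of an admissible space $X$ that agree on
  $\bar\pi$. Suppose that there are $a\in f\Lambda e$ and $b\in e\Lambda f$ with
  \[
    ba=e,\qquad ab=f,\qquad a\equiv b\equiv e\equiv f \pmod J.
  \]
  Then $X_e\simeq X_f$.
\end{proposition}
\begin{proof}
  The elements $a-fe$ and $b-ef$ lie in $J$. By Lemma~\ref{lem:ring}, they are
  induced by cyclic endomorphisms $j$ and $k$, respectively. Choose maps
  realizing $1+j$ and $1+k$, and put
  \[
    u=r_f(1+j)i_e\colon X_e\to X_f,
    \qquad
    v=r_e(1+k)i_f\colon X_f\to X_e .
  \]
  On $V(X)$ we have $f(1+j)e=a$ and $e(1+k)f=b$. On $\Pi(X)$ we have
  \[
    i_e\,vu\,r_e=e(1+k)f(1+j)e=efe+c,
    \qquad\text{where}\qquad
    c=efje+ekfe+ekfje .
  \]
  By Lemma~\ref{lem:cyclic}, the endomorphism $c$ is cyclic, and therefore
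  \[
    m=ef'e-c
  \]
  is realizable. Its image lies in $e\Pi(X)$, and
  \begin{equation}\label{eq:complement}
    i_e\,vu\,r_e+m=efe+ef'e=e .
  \end{equation}

  On $V(X)$, equation~\eqref{eq:complement} gives $m=e-ba=0$. Since $e$ and $f$
  agree on $\bar\pi$, the endomorphism $f'e$ is trivial on $\bar\pi$. So is $c$,
  and hence $m$ has central image on $\pi_1(X)$. Lemma~\ref{lem:nilpotent} now
  shows that $m$ is degreewise nilpotent.

  On $\Pi(X_e)=e\Pi(X)$, equation~\eqref{eq:complement} reads $vu+m=1$. By the
  fact on complementary endomorphisms in Section~\ref{sec:prelim}, $vu$ is an
  automorphism of $\Pi(X_e)$. By symmetry, $uv$ is an automorphism of
  $\Pi(X_f)$. Thus $u$ is an isomorphism on all homotopy groups, and so a
  homotopy equivalence.
\end{proof}

\begin{theorem}[Finiteness of factors]\label{thm:finite}
  Let $X$ be admissible, for example finitely dominated.
  \begin{enumerate}
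  \item Up to homotopy equivalence, $X$ has only finitely many factors.
  \item There is a bound on the length $s$ of decompositions
    $X\simeq X_1\times\dots\times X_s$ into noncontractible spaces.
  \end{enumerate}
  Consequently $X$ is a finite product of primes, and it has only finitely many
  prime factorizations up to homotopy equivalence of the factors.
\end{theorem}
\begin{proof}
  (1) Let $e_0,e_1,e_2,\dots$ be a sequence of projections. We must show that two
  of the spaces $X_{e_l}$ are homotopy equivalent. A quotient of $\Z^N$ is a
  finite product of rings $\Z/n$ with $n\geq0$, so it has finitely many
  idempotents and finitely many units. By Proposition~\ref{prop:pi1} and
  Lemmas~\ref{lem:jz} and~\ref{lem:ring}, we may therefore pass to a subsequence
  in which all $e_l$ agree on $\bar\pi$, are isomorphic in $\Lambda$, and have the
  same image $\varepsilon$ in $\Lambda/J$.

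  Choose $a_l\in e_l\Lambda e_0$ and $b_l\in e_0\Lambda e_l$ with $b_la_l=e_0$ and
  $a_lb_l=e_l$. Modulo $J$, these are mutually inverse units of the ring
  $\varepsilon(\Lambda/J)$, which is again a quotient of $\Z^N$. So there are
  indices $p\neq q$ with $a_p\equiv a_q$, and hence $b_p\equiv b_q$, modulo $J$.
  The elements
  \[
    e=e_p,\qquad f=e_q,\qquad a=a_qb_p,\qquad b=a_pb_q
  \]
  satisfy the hypotheses of Proposition~\ref{prop:criterion}, so
  $X_{e_p}\simeq X_{e_q}$.

  (2) The projections onto those $X_l$ with nonabelian fundamental group induce
  pairwise different endomorphisms of $\bar\pi$. Their number is bounded by
  Proposition~\ref{prop:pi1}. Every other $X_l$ has $V(X_l)\neq0$, by the
  Hurewicz theorem. The number of these is bounded because
  $V(X)\cong\bigoplus_lV(X_l)$ is a finitely generated abelian group.

  Finally, a decomposition of maximal length consists of primes, and (1) and (2)
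  leave only finitely many possible lists of factors.
\end{proof}

We now translate this into Borsuk's language. A compact metric space is an
\emph{FANR} if it is shape dominated by a finite polyhedron; compact ANRs are
examples. The shape of a compactum $Y$ is a factor of the shape of $X$ if $X$ has
the shape of $Y\times Z$ for some compactum $Z$. We use the theorem that every
FANR has the shape of a finitely dominated, possibly disconnected, CW complex.
It is due to Edwards and Geoghegan~\cite{EdwardsGeoghegan} in the pointed case,
and Hastings and Heller~\cite{HastingsHeller} removed the assumption on base
points.

\begin{corollary}[Borsuk's problem]\label{cor:borsuk}
  The shape of a nonempty FANR, and in particular of a nonempty compact ANR, has
  only finitely many factors and is a finite product of prime shapes.
\end{corollary}
\begin{proof}
  For an FANR $Y$, let $K_Y$ be a CW complex of the same shape. Shape and homotopy
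  type agree on CW complexes, so the homotopy type of $K_Y$ and the shape of $Y$
  determine each other. Suppose that the FANR $X$ has the shape of $Y\times Z$.
  Then $Y$ and $Z$ are shape dominated by $X$, so they are FANRs. Write them as
  limits of towers of finite polyhedra $(Y_n)$ and $(Z_n)$. In the pro-homotopy
  category these towers are isomorphic to $K_Y$ and $K_Z$. Hence
  $(Y_n\times Z_n)$ is isomorphic to $K_Y\times K_Z$, and so
  $K_X\simeq K_Y\times K_Z$.

  Let $c$ be the number of components of $K_X$, which is finite. Then $K_Y$ has at
  most $c$ components, and each is a factor of a component of $K_X$.
  Theorem~\ref{thm:finite}(1) leaves finitely many possibilities for $K_Y$. In a
  decomposition of $K_X$ into noncontractible factors, at most $\log_2c$ factors
  are disconnected, and Theorem~\ref{thm:finite}(2) bounds the number of connected
  ones. So the shape of $X$ has a decomposition of maximal length, and its factors
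  are prime.
\end{proof}

\begin{remark}
  If $G$ is a finitely generated group with a finite-dimensional $K(G,1)$, then
  that space is admissible. So $G$ has only finitely many direct factors up to
  isomorphism. On the other hand, finite dimension alone does not suffice for
  Theorem~\ref{thm:finite}. The wedge of the Moore spaces $S^2\cup_pe^3$ over all
  primes $p$ is simply connected and three-dimensional, and by the K\"unneth
  theorem each of its wedge summands $S^2\cup_pe^3$ is a factor.
\end{remark}

\subsection{Cancellation and unique factorization}\label{sec:cancel}

To apply Proposition~\ref{prop:refinement}, we need to know that cyclic
endomorphisms are degreewise nilpotent. The first step is rational.

\begin{lemma}[Gottlieb~\cite{Gottlieb}]\label{lem:gottlieb}
  Let $Z$ be finitely dominated with $\chi(Z)\neq0$. Then every cyclic
  endomorphism $j$ of $\Pi(Z)$ maps $V(Z)$ into its torsion subgroup.
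\end{lemma}
\begin{proof}
  Suppose that $\alpha\in\pi_n(Z)$ and that the Hurewicz image of $j\alpha$ has
  infinite order. A witness for $j$ gives a map $G\colon S^n\times Z\to Z$ that
  restricts, up to homotopy, to $j\alpha$ and to the identity. With $s$ the
  generator of $H^n(S^n;\Q)$, write $G^*y=1\otimes y+s\otimes\theta y$. Then
  $\theta$ is a derivation of $H^*(Z;\Q)$ of degree $-n$, and $\theta x=1$ for
  some $x\in H^n(Z;\Q)$.

  If $n$ is even, then $\theta(x^k)=kx^{k-1}$, so all powers of $x$ are nonzero.
  This is impossible. If $n$ is odd, then $x^2=0$ and $\theta(xy)=y-x\theta y$. So
  multiplication by $x$ is an exact differential of odd degree on $H^*(Z;\Q)$,
  which forces $\chi(Z)=0$.
\end{proof}

\begin{lemma}\label{lem:euler}
  Let $Z$ be finitely dominated with $\chi(Z)\neq0$. Then every cyclic
  endomorphism $j$ of $\Pi(Z)$ is degreewise nilpotent.
\end{lemma}
\begin{proof}
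  By Lemma~\ref{lem:gottlieb}, the positive powers of $j$ induce only finitely
  many endomorphisms of $V(Z)$. So some positive power $u$ of $j$ is idempotent on
  $V(Z)$. By Lemma~\ref{lem:cyclic}, $u$ is cyclic, $v=1-u$ is realizable, and
  $uv=u-u^2$ is cyclic. In particular $uv$ is realizable and central, and it
  vanishes on $V(Z)$. It is degreewise nilpotent by Lemma~\ref{lem:nilpotent}.

  Lemma~\ref{lem:fitting} now gives a splitting $Z\simeq T\times T'$ in which
  $\Pi(T)=\bigcup_k\ker v^k$. The restriction of $u$ to $\Pi(T)$ is an
  automorphism, and it is cyclic by Lemma~\ref{lem:cyclic}(4). A witness for it is
  a map $T\times T\to T$ that is a homotopy equivalence on each axis.
  Precomposing with the inverses of these equivalences makes $T$ an H-space. It
  is finitely dominated, and $\chi(T)\neq0$ because $\chi(T)\chi(T')=\chi(Z)$. By
  the theorems of Hopf and Browder, $T$ is contractible. The last claim of
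  Lemma~\ref{lem:fitting} shows that $u$, and hence $j$, is degreewise nilpotent.
\end{proof}

\begin{theorem}[Cancellation and uniqueness]\label{thm:cancel}
  Let $Z$ be finitely dominated with $\chi(Z)\neq0$, and let $X$ and $Y$ be
  arbitrary spaces.
  \begin{enumerate}
  \item If $Z$ is prime and a factor of $X\times Y$, then it is a factor of $X$ or
    of $Y$.
  \item If $X\times Z\simeq Y\times Z$, then $X\simeq Y$.
  \item The prime factorization of $Z$ is unique up to order and homotopy
    equivalence.
  \end{enumerate}
\end{theorem}
\begin{proof}
  By Lemma~\ref{lem:euler}, we may apply Proposition~\ref{prop:refinement} with
  $Y_2=Z$.

  (1) Take $Z_1=X$ and $Z_2=Y$. We obtain $Z\simeq P_{21}\times P_{22}$, where
  $P_{21}$ is a factor of $X$ and $P_{22}$ is a factor of $Y$. One of the two is
  contractible, so the other is equivalent to $Z$.

  (2) By Theorem~\ref{thm:finite}, $Z$ is a finite product of primes. Each is
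  finitely dominated and has nonzero Euler characteristic. Cancelling them one at
  a time, we may assume that $Z$ is prime. A common refinement gives
  \[
    X\simeq P_{11}\times P_{12},\qquad
    Y\simeq P_{11}\times P_{21},\qquad
    P_{21}\times P_{22}\simeq Z\simeq P_{12}\times P_{22}.
  \]
  If $P_{22}$ is contractible, then $P_{12}\simeq Z\simeq P_{21}$. Otherwise
  $P_{12}$ and $P_{21}$ are both contractible, since $Z$ is prime. In either case
  $X\simeq Y$.

  (3) Given two prime factorizations, repeated use of (1) shows that any prime in
  the first is a factor of a prime in the second, and hence equivalent to it. We
  cancel it by (2) and continue by induction on the length.
\end{proof}

\begin{remark}\label{rem:sharp}
  The proof of (3) shows more generally that, in any two prime factorizations of
  a finitely dominated space, the primes of nonzero Euler characteristic are the
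  same, with the same multiplicities. Connectedness cannot be dropped from (3).
  Reading sums as disjoint unions and $x$ as $S^2$, the familiar identity
  $(1+x+x^2)(1+x^3)=(1+x)(1+x^2+x^4)$ gives two different prime factorizations of
  a polyhedron of Euler characteristic $63$.
\end{remark}

\section{Conclusions}

Factors of finite polyhedra are much better behaved than homotopy retracts. Every
finitely dominated homotopy type has finitely many of them
(Theorem~\ref{thm:finite}), and the connected finitely dominated types of nonzero
Euler characteristic form a free commutative monoid
(Theorem~\ref{thm:cancel}). The reason is that a splitting provides a binary
operation $\mu_e$, whereas a retraction provides only an idempotent. Combining two
such operations produces cyclic maps, and these supply the additive structure that
self-maps of a general space lack.

Our argument does not give an explicit bound on the number of factors, since it
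depends on the class numbers of the ring $\Lambda$. It also leaves open which
finite polyhedra of Euler characteristic zero can be cancelled from products.

\begin{thebibliography}{99}

\bibitem{Borsuk1970}
K.~Borsuk. Some remarks concerning the shape of pointed compacta.
\emph{Fund. Math.} 67, 1970.

\bibitem{Borsuk1975}
K.~Borsuk. \emph{Theory of Shape}. Monografie Matematyczne 59. PWN, Warsaw, 1975.

\bibitem{Browder}
W.~Browder. Torsion in H-spaces. \emph{Ann. of Math.} 74, 1961.

\bibitem{Charlap}
L.~S. Charlap. Compact flat Riemannian manifolds: I. \emph{Ann. of Math.} 81,
1965.

\bibitem{EdwardsGeoghegan}
D.~A. Edwards and R.~Geoghegan. Shapes of complexes, ends of manifolds, homotopy
limits and the Wall obstruction. \emph{Ann. of Math.} 101, 1975. Correction in
volume 104, 1976.

\bibitem{FeitThompson}
W.~Feit and J.~G. Thompson. Solvability of groups of odd order.
\emph{Pacific J. Math.} 13, 1963.

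\bibitem{Gottlieb}
D.~H. Gottlieb. Evaluation subgroups of homotopy groups. \emph{Amer. J. Math.}
91, 1969.

\bibitem{Gray}
B.~Gray. On decompositions in homotopy theory. \emph{Trans. Amer. Math. Soc.}
358, 2006.

\bibitem{HastingsHeller}
H.~M. Hastings and A.~Heller. Homotopy idempotents on finite-dimensional
complexes split. \emph{Proc. Amer. Math. Soc.} 85, 1982.

\bibitem{HiltonRoitberg}
P.~Hilton and J.~Roitberg. On principal $S^3$-bundles over spheres.
\emph{Ann. of Math.} 90, 1969.

\bibitem{Hopf}
H.~Hopf. \"Uber die Topologie der Gruppen-Mannigfaltigkeiten und ihre
Verallgemeinerungen. \emph{Ann. of Math.} 42, 1941.

\bibitem{Kol1996}
D.~Ko{\l}odziejczyk. There exists a polyhedron dominating infinitely many
different homotopy types. \emph{Fund. Math.} 151, 1996.

\bibitem{Kol2003}
D.~Ko{\l}odziejczyk. Polyhedra with finite fundamental group dominate finitely
many different homotopy types. \emph{Fund. Math.} 180, 2003.

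\bibitem{Kol2007}
D.~Ko{\l}odziejczyk. Polyhedra with virtually polycyclic fundamental groups have
finite depth. \emph{Fund. Math.} 197, 2007.

\bibitem{Kol2017}
D.~Ko{\l}odziejczyk. Cartesian powers of shapes of FANR's and polyhedra.
\emph{Topology Appl.}, 2017.

\bibitem{Lady}
E.~L. Lady. Summands of finite rank torsion free abelian groups.
\emph{J. Algebra} 32, 1974.

\bibitem{Lam}
T.~Y. Lam. \emph{A First Course in Noncommutative Rings}. Second edition.
Springer, 2001.

\bibitem{Reiner}
I.~Reiner. \emph{Maximal Orders}. Academic Press, 1975.

\bibitem{Varadarajan}
K.~Varadarajan. Generalised Gottlieb groups. \emph{J. Indian Math. Soc.} 33,
1969.

\bibitem{Wilkerson}
C.~Wilkerson. Genus and cancellation. \emph{Topology} 14, 1975.

\bibitem{FiniteByCyclic}
A positive answer to a question of K.~Borsuk on the capacity of polyhedra with
finite by cyclic fundamental group. Preprint, arXiv:2307.15502, 2023.

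\end{thebibliography}

\end{document}
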